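\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bfa}{\mathbf{A}}
\newcommand{\bfb}{\mathbf{B}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\Ex}{\mathop{\mathbb{E}}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PCSP}{\mathrm{PCSP}}
\newcommand{\valid}{\mathrm{valid}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\lab}{\mathrm{lab}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}

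\begin{document}

\title{Between Easy and Hard:\\ No Dichotomy for Valued Promise CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On finite domains, decision constraint satisfaction problems (CSPs) and exact optimization of valued CSPs obey P versus NP-hard dichotomies. We show that their common generalization, valued promise CSPs, has no such dichotomy unless the Exponential Time Hypothesis fails.

For every $\epsilon>0$ we construct a valued CSP on a finite domain, whose only hard constraint is an equivalence relation, for which distinguishing value at least $c$ from value below $s$ is neither in P nor NP-hard. This holds for all $c$ sufficiently close to $1$ and all $s\in[\epsilon,1-\epsilon]$, so Raghavendra's sharp threshold theorem does not extend to hard constraints. On $N$ variables, the problem is solvable in time $2^{O(N^\gamma)}$ for every $\gamma>0$, yet it encodes 3SAT with $(\log N)^{2-o(1)}$ clauses. The algorithm rests on a commutation theorem for conditional low-rank approximations.
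\end{abstract}

\section{Introduction}

Must a fixed constraint problem be either easy or as hard as possible? For NP as a whole the answer is no, by Ladner's theorem~\cite{Ladner}. For Constraint Satisfaction Problems (CSPs) on finite domains the answer has been yes so consistently that the search for dichotomies has shaped the area.

For exact solvability the picture is complete. Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk} proved the dichotomy for decision CSPs conjectured by Feder and Vardi~\cite{FV}. It extends to finite-valued CSPs~\cite{TZ} and to general-valued CSPs~\cite{KO,KKR}, in which soft constraints are combined with hard ones.

For approximation, the counterpart is Raghavendra's theorem~\cite{Raghavendra}. Fix a finite-valued CSP and consider the problem of distinguishing value at least $c$ from value below $s$. There is a curve in the $(c,s)$-plane below which semidefinite programming solves the problem. Above the curve the problem is NP-hard under the Unique Games Conjecture~\cite{Khot}, a proof of which was recently announced~\cite{OpenAI}. Intermediate problems therefore cannot fill an open set of pairs $(c,s)$. Two regimes lie outside this theorem, and both are being classified case by case: hard constraints~\cite{KMTV,KZ} and perfect completeness~\cite{BKM}.

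Barto, Butti, Kazda, Viola, and \v{Z}ivn\'y~\cite{BBKVZ} placed all these problems, together with promise CSPs~\cite{BG,BBKO}, in the single framework of \emph{valued promise CSPs}. They proved that the complexity of such a problem is determined by its symmetries, as a step towards a uniform description of the boundary of tractability. It is natural to expect NP-hardness to begin where tractability ends.

\smallskip
We show that it does not. Under the Exponential Time Hypothesis (ETH), there are valued promise CSPs on finite domains that are neither in P nor NP-hard (Theorem~\ref{thm:main}). The examples use a single valued structure, and their only hard constraint is an equivalence relation. They are not a boundary effect either: the intermediate pairs $(c,s)$ fill a rectangle in which $s$ ranges over almost all of $[0,1]$. Variants have perfect completeness and no hard constraints, or belong to the constant factor setting (Corollary~\ref{cor:variants}).

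The earlier intermediate problems in constraint satisfaction that we know of use infinite domains~\cite{BodGro,BBHS} or restrict the instances, as free games~\cite{AIM} do. On finite domains, the closest result is due to Larrauri~\cite{Larrauri}. He showed that rounding relaxations of promise CSPs can be as hard as any total NP search problem, although the corresponding decision problems are in P. Our problems are decision problems, the template is fixed and finite, and the instances are arbitrary.

The idea is as follows. The hard constraints divide an instance into clusters, each with a common \emph{tag}. Every cluster carries a Label Cover instance, and most of the payoff can be earned by solving the clusters separately. The rest of the payoff, which a \textsf{yes} instance has to collect, requires the tags of different clusters to form a secret sharing of the labels. We prove that this forces the clusters to have approximate dimension $N^{o(1)}$, so that $N^{o(1)}$ levels of the Lasserre hierarchy can label them. On the other hand, a cluster can hold about $\log^2N$ independent labels, which is too many for polynomial time.

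Several ingredients come from earlier work. The sharing composes the Hadamard code with itself, as in recursive private information retrieval~\cite{CGKS,Ambainis}. The bound on the dimension is in the spirit of lower bounds for two-query locally decodable codes~\cite{KdW}. Rounding by conditioning goes back to~\cite{BRS,GS}, and we use the sampling argument of~\cite{FKV}. The main new tool is Theorem~\ref{thm:commute}, which says that certain low-rank projections commute. It was suggested by the one-basedness result of Chevalier and Hrushovski~\cite{CH} for scattered interpretable Hilbert spaces, but its hypothesis and proof are different.

In Section~\ref{sec:template} we define the template and derive the main result from two propositions. Section~\ref{sec:fields} proves the commutation theorem. Sections~\ref{sec:algorithm} and~\ref{sec:reduction} then prove the two propositions, an algorithm and a reduction.

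\section{Valued Promise CSP}\label{sec:template}

\subsection{Preliminaries}

We identify $\zz_m$ with the set of integers $\{0,\dots,m-1\}$ and write $a\bmod m$ for the residue in this set. The following is the single-sorted case of the definition in~\cite{BBKVZ}.

\begin{definition}[Valued PCSP]
A \emph{valued structure} $\bfa$ consists of a finite set $A$ and finitely many payoff functions $\phi^{\bfa}:A^k\to\mathbb{Q}\cup\{-\infty\}$. An \emph{instance} is a formula $\Phi=\sum_e w_e\,\phi_e(\mathbf{u}_e)$, where the $\mathbf{u}_e$ are tuples of variables and the weights $w_e\geq0$ are rationals with sum $1$. The value of an assignment $h$ is $\Phi^{\bfa}(h)=\sum_e w_e\,\phi_e^{\bfa}(h\mathbf{u}_e)$, where $0\cdot-\infty=-\infty$.

For valued structures $\bfa,\bfb$ in the same signature and rationals $c,s$, the problem $\PCSP(\bfa,\bfb,c,s)$ is to output \textsf{yes} if $\Phi^{\bfa}(h)\geq c$ for some $h$, and \textsf{no} if $\Phi^{\bfb}(h)<s$ for all $h$. The two cases are required to be disjoint.
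\end{definition}

We write $N$ for the number of variables of $\Phi$ and $\Ex_e$ for the average over its constraints with respect to the weights. ETH states that 3SAT with $n$ clauses cannot be solved in time $2^{o(n)}$~\cite{IPZ}.

\begin{definition}[Intermediate problem]\label{def:intermediate}
We call a problem \emph{intermediate} if
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item for every $\gamma>0$ it can be solved in time $2^{O(N^\gamma)}\poly(|\Phi|)$, and
\item 3SAT with $n$ clauses reduces to it in time $2^{n^{1/2+o(1)}}$.
\end{enumerate}
\end{definition}

Under ETH, an intermediate problem is not in P by (ii). It is not NP-hard either, even under Turing reductions: a reduction from 3SAT running in time $n^k$, combined with (i) for $\gamma=1/(2k)$, would solve 3SAT in time $2^{O(\sqrt n)}$.

\subsection{The template}

The template depends on integers $R\geq2$ and $m_2\geq m_1\geq q$, where $q=R^2$, and on a rational $\theta\in(0,1)$. We identify $\zz_R\times\zz_R$ with $\zz_q$. The elements $p=(j,l)$ of $J=\zz_{m_1}\times\zz_{m_2}$ are called \emph{positions}.

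\begin{definition}[Sharing]\label{def:sharing}
An array $(t_p)_{p\in J}$ of elements of $\zz_{m_2}$ is a \emph{sharing} of $x\in\zz_q$ if there are $y_j\in\zz_{m_1}$ such that, for all $(j,l)\in J$,
$$
y_j=(y_0+jx)\bmod m_1
\qquad\text{and}\qquad
t_{j,l}=(t_{j,0}+l\,y_j)\bmod m_2 .
$$
\end{definition}

The domain is $A=\zz_{m_2}\times\zz_R$. We call the two components of an element its \emph{tag} and its \emph{label}. All payoff functions have arity $2|J|$, and we write their arguments as
$$
\ba=\big((t_p,b_p),(t'_p,b'_p)\big)_{p\in J},\qquad x_p=(b_p,b'_p)\in\zz_q .
$$
The tuple $\ba$ is \emph{feasible} if $t_p=t'_p$ for all $p$. It is \emph{valid} if it is feasible, all the $x_p$ are equal to the same $x$, and $(t_p)_{p\in J}$ is a sharing of $x$.

For a relation $\rho\subseteq\zz_q$, let $\valid_\rho(\ba)$ be $1$ if $\ba$ is valid and $x\in\rho$, and $0$ otherwise. Let $\sat_\rho(\ba)$ be the fraction of positions $p$ with $x_p\in\rho$. Note that $\valid_\rho\leq\sat_\rho$ and that $\sat_\rho$ depends only on the labels.

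\begin{definition}[The structure $\bfa$]
The valued structure $\bfa$ has one payoff function for each $\rho\subseteq\zz_q$, given by
$$
\phi_\rho^{\bfa}(\ba)=
\begin{cases}
\theta\,\valid_\rho(\ba)+(1-\theta)\,\sat_\rho(\ba)&\text{if $\ba$ is feasible,}\\
-\infty&\text{otherwise.}
\end{cases}
$$
\end{definition}

Let $\Phi$ be an instance, and let $\rho_e$ be the relation of its constraint $e$. Join two variables if they occupy the same position of some constraint. We call the connected components of this graph \emph{clusters}. An assignment has finite value exactly when the tag is constant on each cluster, and we call such assignments feasible. We define
$$
\val(\Phi)=\max_h\ \Ex_e\valid_{\rho_e}(h\mathbf{u}_e),
\qquad
\lab(\Phi)=\max_h\ \Ex_e\sat_{\rho_e}(h\mathbf{u}_e),
$$
where $h$ ranges over feasible assignments. Every choice of labels becomes feasible when all tags are set to $0$. So $\lab(\Phi)$ is the optimum of an unconstrained problem on labels, and $\lab(\Phi)\geq\val(\Phi)$.

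\subsection{Main result}

\begin{theorem}[No dichotomy]\label{thm:main}
For every rational $\epsilon\in(0,1/2)$ there are parameters $R,m_1,m_2,\theta$ and a number $\eta\in(0,\epsilon)$ such that $\PCSP(\bfa,\bfa,c,s)$ is intermediate for all rationals $c\in[1-\eta,1]$ and $s\in[\epsilon,1-\epsilon]$. In particular, under ETH, all these problems are neither in P nor NP-hard.
\end{theorem}

The theorem follows from two propositions, which are proved in Sections~\ref{sec:algorithm} and~\ref{sec:reduction}.

\begin{proposition}[Algorithm]\label{prop:algorithm}
For every $R$ and $\delta>0$ there are integers $m_1,m_2$, and $M\geq1$ with the following property. For every $\gamma>0$, one can compute from $\Phi$, in time $2^{O(N^\gamma)}\poly(|\Phi|)$, a rational $\nu\geq0$ such that
$$
\val(\Phi)\leq1-\nu\qquad\text{and}\qquad\lab(\Phi)\geq1-\delta-M\nu .
$$
\end{proposition}

\begin{proposition}[Reduction]\label{prop:reduction}
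For every $\delta>0$ there is $R$ such that the following holds for all $m_1,m_2$. A 3CNF formula with $n$ clauses can be transformed, in time $2^{n^{1/2+o(1)}}$, into an instance $\Phi$ such that $\val(\Phi)=1$ if the formula is satisfiable and $\lab(\Phi)\leq\delta$ if it is not.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta=\theta=\epsilon/4$. Take $R$ from Proposition~\ref{prop:reduction} and then $m_1,m_2,M$ from Proposition~\ref{prop:algorithm}. Put $\eta=\theta\epsilon/(4M)$.

The algorithm accepts if and only if $\nu\leq\eta/\theta$. A \textsf{yes} instance satisfies $1-\eta\leq\theta\,\val(\Phi)+1-\theta$, so $\nu\leq1-\val(\Phi)\leq\eta/\theta$ and the instance is accepted. An accepted instance satisfies $\lab(\Phi)\geq1-\epsilon/2$. It therefore has an assignment of value at least $(1-\theta)(1-\epsilon/2)\geq1-\epsilon\geq s$ and is not a \textsf{no} instance.

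For the reduction, $\val(\Phi)=1$ gives an assignment of value $1$. If $\lab(\Phi)\leq\delta$, then every assignment has value at most $\delta<s$, because $\valid_\rho\leq\sat_\rho$.
\end{proof}

The same propositions cover three related settings. The third is the constant factor setting of~\cite[Appendix~C]{BBKVZ}. There a factor $\kappa$ is fixed, the completeness $c$ is part of the input, and the soundness is $\kappa c$.

\begin{corollary}[Variants]\label{cor:variants}
Let $\epsilon\in(0,1/2)$ be rational. There are valued structures as follows for which the listed problems are intermediate for all rationals $s,\kappa\in[\epsilon,1-\epsilon]$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\PCSP(\bfa_0,\bfa_0,1,s)$, where $\bfa_0$ is $[0,1]$-valued.
\item $\PCSP(\bfa_1,\bfb_1,1,s)$, where $\bfa_1$ and $\bfb_1$ are $\{0,1\}$-valued.
\item The constant factor problem over $(\bfa_2,\bfb_2,\kappa)$.
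\end{enumerate}
\end{corollary}

\begin{proof}
We keep the parameters from the previous proof. For (i) and (ii), we first delete the constraints of weight zero and then accept if and only if $\nu=0$. In both cases a \textsf{yes} instance has $\val(\Phi)=1$ and is accepted, while an accepted instance has $\lab(\Phi)\geq1-\delta$.

(i) Obtain $\bfa_0$ from $\bfa$ by replacing $-\infty$ with $0$. An accepted instance has value at least $(1-\theta)(1-\delta)\geq s$. The reduction is analysed as before.

(ii) Interpret $\phi_\rho$ in $\bfa_1$ as $\valid_\rho$. Interpret it in $\bfb_1$, whose domain is $\zz_R$, as the indicator of $\sat_\rho\geq1/2$. By Markov's inequality, the optimum in $\bfb_1$ is at least $1-2\delta\geq s$ if $\lab(\Phi)\geq1-\delta$, and at most $2\delta<s$ if $\lab(\Phi)\leq\delta$.

(iii) In $\bfa_2$, let $\phi_\rho$ be $1$ if $\valid_\rho=1$, let it be $1-M/\epsilon$ on the other feasible tuples, and $-\infty$ on the rest. In $\bfb_2$, let it be $\sat_\rho$. The two optima are $1-(M/\epsilon)(1-\val(\Phi))$ and $\lab(\Phi)$. Accept if and only if $c\leq1-(M/\epsilon)\nu$. Then \textsf{yes} instances are accepted, and accepted instances satisfy $\kappa c\leq1-\delta-M\nu\leq\lab(\Phi)$. In the reduction we set $c=1$.
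\end{proof}

\section{Local fields}\label{sec:fields}

This section does not involve CSPs. Consider a random vector together with a random variable that takes at most $N$ values. We split the vector into a part that has rank $N^{o(1)}$ given the variable and a part that is spread over polynomially many dimensions. We show that the splittings for any two variables are compatible.

\subsection{Definitions}

Fix a nonprincipal ultrafilter on the positive integers. Limits in $n$ are taken along it, and ``for almost all $n$'' means on a set in the ultrafilter. Fix also integers $N_n\geq2$ tending to infinity and finite probability spaces $E_n$ with full support. We usually omit the index $n$. Hilbert spaces are complex, inner products are linear in the first argument, and $\preceq$ is the positive semidefinite order.

A \emph{partition} is a sequence $\alpha=(\alpha_n)$ of maps on $E_n$, each taking at most $N_n$ values. A sequence $K=(K_n)$ of reals $K_n\geq1$ is \emph{small} if $\lim\log K_n/\log N_n=0$. Sums and products of small sequences are small.

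\begin{definition}[Field]
Let $H=(H_n)$ be a sequence of finite-dimensional Hilbert spaces. A \emph{field} is a sequence $T=(T_n)$ of maps $T_n:E_n\to H_n$ with $\sup_{n,e}\|T_n(e)\|<\infty$. We put
$$
\langle T,T'\rangle=\lim_n\Ex_{e}\,\langle T_n(e),T'_n(e)\rangle .
$$
Identifying fields at distance zero and completing gives a Hilbert space $\mathcal{H}(H)$.
\end{definition}

Fields can be tensored pointwise. Since $\|T\otimes T'\|\leq\|T\|\sup_{n,e}\|T'_n(e)\|$, this respects the identification and is continuous in each factor when the other is fixed.

For a partition $\alpha$ and a value $v$ of $\alpha$, the \emph{conditional covariance} of $T$ is the operator
$$
C^T_\alpha(v)=\Ex\big[\,T(e)T(e)^*\mid\alpha(e)=v\,\big].
$$

\begin{definition}[Local and spread fields]
A field $T$ is \emph{$\alpha$-local} if there are a small $K$ and subspaces $W_v$ of dimension at most $K$ such that $T(e)\in W_{\alpha(e)}$ for all $e$. It is \emph{$\alpha$-spread}, with exponent $\gamma>0$, if for almost all $n$ we have $C^T_\alpha(v)\preceq N^{-\gamma}I$ for every $v$.

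The $\alpha$-local fields form a linear space. We denote by $P_\alpha$ the orthogonal projection onto its closure in $\mathcal{H}(H)$, using the same symbol for every $H$.
\end{definition}

\begin{example}
Fix $k$ and let $N=n^k$. Let $E_n$ be uniform on the pairs $(X,i)$, where $X$ is a $k$-element subset of $\{1,\dots,n\}$ and $i\in X$. Let $\alpha(X,i)=X$ and $\beta(X,i)=X\setminus\{i\}$. The field that maps $(X,i)$ to the $i$-th basis vector of $\cc^n$ is $\alpha$-local and $\beta$-spread. Hence $P_\beta$ maps the indicator vector of $X$ to that of $X\setminus\{i\}$.
\end{example}

For a sequence $K\geq1$, the \emph{truncation} $T^{\alpha,K}$ is the field $e\mapsto\Pi_{\alpha(e)}T(e)$, where $\Pi_v$ projects onto the span of the eigenvectors of $C^T_\alpha(v)$ with eigenvalue at least $1/K$. The rank of $\Pi_v$ is $O(K)$, so $T^{\alpha,K}$ is $\alpha$-local when $K$ is small. For every $\gamma>0$, the field $T-T^{\alpha,N^\gamma}$ is $\alpha$-spread.

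\begin{lemma}[Properties of $P_\alpha$]\label{lem:projection}
Let $T,T'$ be fields.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $T$ is $\alpha$-spread, then $P_\alpha T=0$.
\item There is a small $K$ such that $T-T^{\alpha,K}$ is a limit of $\alpha$-spread fields. Consequently, $P_\alpha T=T^{\alpha,K}$.
\item $P_\alpha(T\otimes T')=P_\alpha T\otimes P_\alpha T'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let the subspaces $W_v$ have dimension at most $K$, where $K$ is small. The projection of $T(e)$ to $W_{\alpha(e)}$ has mean square norm at most $KN^{-\gamma}$, which tends to $0$. So $T$ is orthogonal to every $\alpha$-local field.

(ii) The function $m(\gamma)=\|T^{\alpha,N^\gamma}\|^2$ is nondecreasing in $\gamma>0$. Let $m_0$ be its infimum. For every $i\geq1$, the set
$$
Z_i=\Big\{n\geq i\ \Big|\ \Ex_e\big\|T_n^{\alpha,N_n^{1/i}}(e)\big\|^2\geq m_0-1/i\Big\}
$$
is in the ultrafilter. Let $i(n)$ be the largest $i$ with $n\in Z_i$, or $1$ if there is none. Then $\lim i(n)=\infty$. So $K_n=N_n^{1/i(n)}$ is small, and $\|T^{\alpha,K}\|^2\geq m_0$.

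For each $\gamma>0$ we have $K\leq N^\gamma$ for almost all $n$, and then the projections defining the two truncations are nested. Therefore
$$
\|T^{\alpha,N^\gamma}-T^{\alpha,K}\|^2=m(\gamma)-\|T^{\alpha,K}\|^2\leq m(\gamma)-m_0 .
$$
As $\gamma\to0$, the spread fields $T-T^{\alpha,N^\gamma}$ thus converge to $T-T^{\alpha,K}$. The last claim follows from (i).

(iii) Let $L,L'$ be the truncations of $T,T'$ given by (ii). The field $L\otimes L'$ is local, and
$$
T\otimes T'-L\otimes L'=(T-L)\otimes T'+L\otimes(T'-L').
$$
The tensor product of a spread field $Y$ with any field is spread, since its conditional covariance is at most a constant times $C^Y_\alpha(v)\otimes I$. Both terms on the right are therefore limits of spread fields, and $P_\alpha$ maps them to $0$.
\end{proof}

\subsection{Commutation}

\begin{theorem}[Commutation]\label{thm:commute}
For any two partitions $\alpha$ and $\beta$, we have $P_\alpha P_\beta=P_\beta P_\alpha$.
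\end{theorem}

The proof builds a sequence of local fields, each spread over polynomially more dimensions than the previous one. If the projections did not commute, none of these fields would vanish. But a local field occupies only $N^{1+o(1)}$ dimensions in total.

\begin{proof}
Let $S=P_\alpha P_\beta$. It is enough to show that $SY=0$ for every $\alpha$-spread field $Y$. Indeed, Lemma~\ref{lem:projection}(ii) then gives $S(1-P_\alpha)=0$. So $S=P_\alpha P_\beta P_\alpha$ is self-adjoint, and $S=S^*=P_\beta P_\alpha$.

Let $Y$ be $\alpha$-spread with exponent $\gamma$. After scaling, $\|Y(e)\|\leq1$ for all $e$. Let $T_0$ be the constant scalar field $1$, and define
$$
T_{i+1}=\big((T_i\otimes Y)^{\beta,K'}\big)^{\alpha,K},
$$
where the small sequences $K',K$ are chosen, for each $i$, by Lemma~\ref{lem:projection}(ii). Then $\|T_i(e)\|\leq1$ for all $e$. In the Hilbert space of fields we have $T_1=SY$ and, by Lemma~\ref{lem:projection}(iii),
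\begin{equation}\label{eq:recursion}
T_{i+1}=S(T_i\otimes Y)=ST_i\otimes T_1 .
\end{equation}

\emph{The fields $T_i$ eventually vanish.} For a field $T$, let $\lambda(T)$ be the sequence of operator norms of $\Ex_eT(e)T(e)^*$. Truncation does not increase $\lambda$, because it replaces each conditional covariance $C$ by $\Pi C\preceq C$.

Each $T_i$ is a truncation with respect to $\alpha$ and some small $K$ (for $T_0$, take $K=1$). If $\Pi_v$ are the corresponding projections, then
$$
T_i(e)T_i(e)^*\preceq\Pi_{\alpha(e)}\qquad\text{and}\qquad\Pi_v\preceq K\,C^{T_i}_\alpha(v).
$$
Hence, for almost all $n$,
$$
C^{T_i\otimes Y}_\alpha(v)\ \preceq\ \Pi_v\otimes C^Y_\alpha(v)\ \preceq\ KN^{-\gamma}\,C^{T_i}_\alpha(v)\otimes I .
$$
Averaging over $v$ gives $\lambda(T_{i+1})\leq\lambda(T_i\otimes Y)\leq KN^{-\gamma}\lambda(T_i)$. By induction, $\lambda(T_i)$ is at most $N^{-i\gamma}$ times a small sequence, for almost all $n$.

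On the other hand, $\alpha$ takes at most $N$ values, so all values of $T_i$ lie in one subspace of dimension at most $NK$. Thus $\Ex_e\|T_i(e)\|^2\leq NK\lambda(T_i)$. It follows that $\|T_i\|=0$ when $i>1/\gamma$.

\emph{If $SY\neq0$, then no $T_i$ vanishes.} We first observe that $S$ is injective on its range. Suppose that $U=SU'$ and $SU=0$. As $P_\alpha U=U$, we have $\|P_\beta U\|^2=\langle SU,U\rangle=0$. Therefore $\|U\|^2=\langle SU',U\rangle=\langle U',P_\beta U\rangle=0$.

Let $f$ be the scalar field $f(e)=\|T_1(e)\|$. Scalar fields are local for every partition, so $S(fT)=f\,ST$ by Lemma~\ref{lem:projection}(iii). Each $T_i$ is in the range of $S$, and hence so is $fT_i$.

We show by induction that $fT_i\neq0$. For $i=0$ this says that $\|SY\|\neq0$. If $fT_i\neq0$, then $f\,ST_i=S(fT_i)\neq0$ by injectivity. Since $\langle f^2ST_i,ST_i\rangle=\|f\,ST_i\|^2>0$, also $f^2ST_i\neq0$. By~\eqref{eq:recursion}, $\|fT_{i+1}\|=\|f^2ST_i\|\neq0$.

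Together, the two parts show that $SY=0$.
\end{proof}

We use the theorem through the following consequence: a field that can be assembled linearly from any $k$ shares is, on average, local for all but $k-1$ of them.

\begin{lemma}[Threshold lemma]\label{lem:threshold}
Let $(\alpha_j)_{j\in\Lambda}$ be finitely many partitions, let $1\leq k\leq|\Lambda|$, and write $\dist_j(T)=\|(1-P_{\alpha_j})T\|$. Suppose that for every $k$-element set $X\subseteq\Lambda$ we have a decomposition $T=T_X+\sum_{j\in X}T_{X,j}$. Then
$$
\sum_{j\in\Lambda}\dist_j(T)^2\ \leq\ (k-1)\|T\|^2+|\Lambda|\sum_X\Big(\|T_X\|+\sum_{j\in X}\dist_j(T_{X,j})\Big)^2 .
$$
\end{lemma}

\begin{proof}
The projections $Q_j=1-P_{\alpha_j}$ commute by Theorem~\ref{thm:commute}. Put $Q_X=\prod_{j\in X}Q_j$. On each joint eigenspace, either fewer than $k$ of the $Q_j$ equal $1$, or some $Q_X$ equals $1$. Hence
$$
\sum_jQ_j\preceq(k-1)I+|\Lambda|\sum_XQ_X .
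$$
Evaluate this at $T$. For $j\in X$ we have $Q_X=Q_XQ_j$, so $\|Q_XT\|\leq\|T_X\|+\sum_{j\in X}\|Q_jT_{X,j}\|$.
\end{proof}

\section{The algorithm}\label{sec:algorithm}

\subsection{The relaxation}

A feasible assignment for $\Phi$ is described by at most $2N$ unconstrained \emph{unknowns}: a tag for each cluster and a label for each variable. The tuple $\ba_e$ assigned to a constraint $e$ is a function of at most $D=3|J|$ unknowns.

Let $\mathcal{J}_d$ be the linear span of the complex functions that depend on at most $d$ unknowns. A \emph{pseudoexpectation of level $d$} is a linear functional $\pE$ on $\mathcal{J}_{2d}$ such that $\pE1=1$ and $\pE|g|^2\geq0$ for all $g\in\mathcal{J}_d$. On the functions of any $d$ fixed unknowns, $\pE$ is the expectation of a probability distribution, and these distributions agree on common unknowns. For $d\geq D$ we put
$$
\nu(\pE)=\Ex_e\,\pE\big[1-\valid_{\rho_e}(\ba_e)\big].
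$$

\begin{proposition}[Rounding]\label{prop:rounding}
For every $R$ and $\delta>0$ there are integers $m_1,m_2$, and $M\geq1$ with the following property. For every $\gamma>0$ there is $N_0$ such that, if $\Phi$ has $N\geq N_0$ variables and $\pE$ has level $\lceil N^\gamma\rceil$, then $\lab(\Phi)\geq1-\delta-M\nu(\pE)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:algorithm}]
Apply Proposition~\ref{prop:rounding} with $\delta/2$ and $\gamma/2$. If $N<N_0$, compute $\nu=1-\val(\Phi)$ by exhaustive search; this works because $\lab(\Phi)\geq\val(\Phi)$.

Otherwise let $d=\lceil N^{\gamma/2}\rceil$, and let $\nu^*$ be the minimum of $\nu(\pE)$ over pseudoexpectations of level $d$. Then $0\leq\nu^*\leq1-\val(\Phi)$ and $\lab(\Phi)\geq1-\delta/2-M\nu^*$.

The number $\nu^*$ is the optimum of a semidefinite program of size $N^{O(d)}$. In terms of the moments of characters, its feasible region is bounded and contains a ball of radius $N^{-O(d)}$ around the uniform distribution, whose moment matrix is the identity. So the ellipsoid method~\cite{GLS} finds $\nu\geq0$ with $\nu^*-\delta/(2M)\leq\nu\leq\nu^*$ in time $N^{O(d)}\poly(|\Phi|)\leq2^{O(N^\gamma)}\poly(|\Phi|)$.
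\end{proof}

It remains to prove Proposition~\ref{prop:rounding}. We first show that the labels, up to a phase, are close to local fields. We then round local fields to an assignment.

\subsection{From sharings to local fields}\label{subsec:local}

Consider any sequence of instances $\Phi_n$ with $N_n\to\infty$ variables, together with pseudoexpectations $\pE_n$ of level at least $D$. Put $\nu=\lim\nu(\pE_n)$. We use Section~\ref{sec:fields} with the following data.
\begin{itemize}
\item $E_n$ is the set of constraints of positive weight, with the weights as probabilities.
\item For $p\in J$, the partition $\alpha_p$ maps a constraint to the cluster of its variables at position $p$.
\item $H_n$ is $\mathcal{J}_D$ with the inner product $\pE[g\overline{g'}]$, modulo vectors of norm zero.
\end{itemize}
Every function $F:A^{2|J|}\to\cc$ defines a field $e\mapsto F(\ba_e)$, which we also denote by $F$. We write $\dist_p(F)=\|(1-P_{\alpha_p})F\|$.

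We write $F\approx F'$ if the two functions agree on valid tuples. In that case the fields are at distance at most $\sqrt\nu\max|F-F'|$. The constants in $O(\cdot)$ below depend only on $R,m_1,m_2$.

Let $\omega=\exp(2\pi\mathrm{i}/m_2)$ and $\varpi=\exp(2\pi\mathrm{i}/m_1)$. Besides $t_p$ and $x_p$, we use the following functions on all tuples:
$$
y_j=(t_{j,1}-t_{j,0})\bmod m_2,\qquad Z_p=\omega^{t_p},\qquad Y_j=\varpi^{y_j},\qquad G_{p,a}=Y_0\cdot\one[x_p=a],
$$
where $a\in\zz_q$. On a valid tuple, $y_j$ is the number from Definition~\ref{def:sharing}. Hence
\begin{equation}\label{eq:shares}
Z_{j,l}\approx Z_{j,0}\,\omega^{ly_j}\qquad\text{and}\qquad Y_j\approx Y_0\,\varpi^{jx_{0,0}} .
\end{equation}

We also need a fact about Vandermonde matrices. Let $\zeta$ be a primitive $m$-th root of unity and let $X\subseteq\zz_m$ have $k$ elements. Then every function on $\{0,\dots,k-1\}$ is a linear combination of the functions $a\mapsto\zeta^{la}$ with $l\in X$, because the nodes $\zeta^l$ are distinct.

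\begin{lemma}[Tags are local]\label{lem:tags}
For every $p$ and $F$, we have $\dist_p(Z_p)=0$ and $\dist_p(Z_pF)=\dist_p(F)$.
\end{lemma}

\begin{proof}
The function $Z_p(\ba_e)$ depends only on the tag of the cluster $v=\alpha_p(e)$, so it is the same element of $H$ for all $e$ with $\alpha_p(e)=v$. This proves the first claim.

This function has modulus $1$. Therefore the two families of vectors $F(\ba_e)$ and $Z_p(\ba_e)F(\ba_e)$, indexed by the $e$ with $\alpha_p(e)=v$, have the same Gram matrix. Some unitary $U_v$ of $H$ thus maps the first family to the second. Applying $U_{\alpha_p(e)}$ at each $e$ is an isometry of fields that permutes the $\alpha_p$-local fields, so it preserves $\dist_p$.
\end{proof}

\begin{lemma}[Labels are almost local]\label{lem:labels}
For every $R$ and $\delta>0$ there are integers $m_1,m_2,M'$ such that every sequence as above satisfies
$$
\Ex_{p\in J}\ \sum_{a\in\zz_q}\dist_p(G_{p,a})^2\leq\delta/2+M'\nu .
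$$
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:threshold} once for each level of the sharing.

Fix $j\in\zz_{m_1}$, and for $a\in\zz_{m_1}$ let $F_a=Z_{j,0}\cdot\one[y_j=a]$. Let $X\subseteq\zz_{m_2}$ have $m_1$ elements. By~\eqref{eq:shares} and the Vandermonde fact, $F_a$ agrees on valid tuples with a linear combination of the $Z_{j,l}$, $l\in X$. Since $\dist_{j,l}(Z_{j,l})=0$, Lemma~\ref{lem:threshold} for the partitions $\alpha_{j,l}$, $l\in\zz_{m_2}$, gives
\begin{equation}\label{eq:outer}
\sum_l\dist_{j,l}(F_a)^2\leq m_1\|F_a\|^2+O(\nu).
\end{equation}
Next, $Z_{j,l}Y_j\approx\sum_a\omega^{la}\varpi^aF_a$. By Lemma~\ref{lem:tags},
$$
\dist_{j,l}(Y_j)=\dist_{j,l}(Z_{j,l}Y_j)\leq\sum_a\dist_{j,l}(F_a)+O(\sqrt\nu).
$$
Square this, and use the Cauchy--Schwarz inequality, \eqref{eq:outer}, and $\sum_a\|F_a\|^2\leq1$. We obtain
\begin{equation}\label{eq:middle}
\Ex_l\,\dist_{j,l}(Y_j)^2\leq\frac{2m_1^2}{m_2}+O(\nu).
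\end{equation}

Now fix $l\in\zz_{m_2}$ and $a\in\zz_q$, and let $G_a=Y_0\cdot\one[x_{0,0}=a]$. Let $X\subseteq\zz_{m_1}$ have $q$ elements. By~\eqref{eq:shares} and the Vandermonde fact, $G_a$ agrees on valid tuples with a linear combination of the $Y_j$, $j\in X$, whose coefficients do not depend on $m_2$. Lemma~\ref{lem:threshold} for the partitions $\alpha_{j,l}$, $j\in\zz_{m_1}$, gives
$$
\sum_j\dist_{j,l}(G_a)^2\leq q\|G_a\|^2+B\sum_j\dist_{j,l}(Y_j)^2+O(\nu),
$$
where $B$ depends only on $q$ and $m_1$. Sum over $a$, average over $l$, and divide by $m_1$. By~\eqref{eq:middle} and $\sum_a\|G_a\|^2=1$,
$$
\Ex_p\sum_a\dist_p(G_a)^2\leq\frac{q}{m_1}+\frac{2qBm_1^2}{m_2}+O(\nu).
$$
Choose $m_1$, and then $m_2$, so that each of the two fractions is at most $\delta/8$. Finally, $G_{p,a}\approx G_a$, so $\dist_p(G_{p,a})^2\leq2\,\dist_p(G_a)^2+O(\nu)$.
\end{proof}

\subsection{From local fields to labels}

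The next lemma is a version of the sampling bound of Frieze, Kannan, and Vempala~\cite{FKV}.

\begin{lemma}[Sampling]\label{lem:sampling}
Let $T,T_1,\dots,T_k$ be independent and identically distributed random vectors of norm at most $1$. Let $\Pi$ project onto the span of the eigenvectors of $\Ex TT^*$ with eigenvalue at least $1/K$. Then the expected squared distance from $T$ to the span of $T_1,\dots,T_k$ is at most $\Ex\|T-\Pi T\|^2+K/k$.
\end{lemma}

\begin{proof}
Let $(u_i)$ be an orthonormal eigenbasis of the range of $\Pi$, with eigenvalues $\lambda_i$. It has at most $K$ elements. The vector
$$
\hat u_i=\frac1{k\lambda_i}\sum_{r=1}^k\langle u_i,T_r\rangle\,T_r
$$
lies in the span of the samples, has mean $u_i$, and satisfies $\Ex\|\hat u_i-u_i\|^2\leq1/(k\lambda_i)$. Write
$$
T-\sum_i\langle T,u_i\rangle\hat u_i=(T-\Pi T)+\sum_i\langle T,u_i\rangle(u_i-\hat u_i).
$$
The vectors $u_i-\hat u_i$ have mean zero and are independent of $T$. The coefficients $\langle T,u_i\rangle$ are pairwise orthogonal random variables with mean squares $\lambda_i$. So all cross terms vanish, and the mean square norm is $\Ex\|T-\Pi T\|^2+\sum_i\lambda_i\Ex\|u_i-\hat u_i\|^2$.
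\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rounding}]
Take $m_1,m_2,M'$ from Lemma~\ref{lem:labels} and put $M=M'+1$. Suppose that the statement fails for some $\gamma$. Then there are instances $\Phi_n$ with $N_n\to\infty$ variables and pseudoexpectations $\pE_n$ of level $\lceil N_n^\gamma\rceil\geq D$ such that
\begin{equation}\label{eq:contra}
\lab(\Phi_n)<1-\delta-M\nu(\pE_n).
\end{equation}
We use the notation of Section~\ref{subsec:local}. By Lemma~\ref{lem:projection}(ii), each $P_{\alpha_p}G_{p,a}$ is a truncation of $G_{p,a}$ with a small parameter. Let $K$ be the maximum of these finitely many parameters, and let $k=\lceil4qK/\delta\rceil$. The sequence $k$ is small, so $|J|kD+D\leq N^\gamma$ for almost all $n$.

For such $n$, we label each cluster $v$ by the following random procedure.
\begin{enumerate}
\item For each position $p$ such that $\alpha_p$ takes the value $v$, sample $k$ independent constraints $e$ conditioned on $\alpha_p(e)=v$. Let $V$ be the set of unknowns on which the sampled constraints depend, so $|V|\leq|J|kD$.
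\item Sample an assignment $\sigma$ to $V$ from the distribution given by $\pE$.
\item Give each variable of $v$, independently, a label drawn from its distribution conditioned on $\sigma$.
\end{enumerate}

Fix a constraint $e$ and a position $p$, and consider the procedure for $v=\alpha_p(e)$. Once $V$ is chosen, $\pE$ gives a probability distribution on $V$ together with the unknowns of $e$. Let $\pi_a$ be the probability, conditioned on $\sigma$, that $x_p(\ba_e)=a$.

Take two independent samples $(b,b')$ and $(\tilde b,\tilde b')$ of $x_p(\ba_e)$ conditioned on $\sigma$. They differ with probability $\sum_a(\pi_a-\pi_a^2)$. The pair of labels produced at position $p$ of $e$ is distributed as $(b,\tilde b')$, or as $(b,b')$ if the two variables coincide. So the probability that this pair is not in $\rho_e$ is at most
\begin{equation}\label{eq:failure}
\pE\big[1-\valid_{\rho_e}(\ba_e)\big]+\Ex_{V,\sigma}\sum_a(\pi_a-\pi_a^2).
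\end{equation}

The random variable $G=G_{p,a}(\ba_e)$ has modulus $\one[x_p(\ba_e)=a]$. Its variance conditioned on $\sigma$ is therefore at least $\pi_a-\pi_a^2$. The expected conditional variance is at most the mean square distance from $G$ to any function of $\sigma$. In particular, it is at most the squared distance in $H$ from $G$ to the span of the vectors $G_{p,a}(\ba_{e'})$, where $e'$ ranges over the $k$ constraints sampled for $v$ and $p$.

We now average over $e$ and apply Lemma~\ref{lem:sampling} on each class of $\alpha_p$. In the limit, the average of $\Ex_{V,\sigma}(\pi_a-\pi_a^2)$ is at most $\dist_p(G_{p,a})^2+\delta/(4q)$. Averaging~\eqref{eq:failure} over $e$ and $p$, and using Lemma~\ref{lem:labels}, we get
$$
\lim\big(1-\lab(\Phi_n)\big)\ \leq\ \nu+\delta/2+M'\nu+\delta/4\ =\ 3\delta/4+M\nu .
$$
This contradicts~\eqref{eq:contra}.
\end{proof}

\section{Reduction from Gap Label Cover}\label{sec:reduction}

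We start from Gap Label Cover of almost linear size. We state only the part of the result that we need.

\begin{theorem}[Moshkovitz and Raz~\cite{MR}]\label{thm:MR}
For every $\delta>0$ there are $R$ and a polynomial-time reduction that maps a 3CNF formula with $n$ clauses to a graph with $n^{1+o(1)}$ edges, in which each edge $(u,u')$ carries a relation $\rho_{uu'}\subseteq\zz_R\times\zz_R$. If the formula is satisfiable, then some labelling of the vertices by $\zz_R$ satisfies the relations of all edges. Otherwise, every labelling satisfies at most a $\delta$-fraction of them.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Take the graph from Theorem~\ref{thm:MR}, and let $U$ be its set of vertices. Index its edges by distinct pairs $(i,k)\in\{1,\dots,r\}^2$, where $r=n^{1/2+o(1)}$. Let $O=\zz_{m_1}^r\times\zz_{m_2}^r$, and let $\one_i$ denote the $i$-th unit vector.

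The set of variables of $\Phi$ is $O\times U$. For every edge $(u,u')$, with index $(i,k)$, and every $(\mathbf{f},\mathbf{g})\in O$, there is one constraint with symbol $\phi_{\rho_{uu'}}$. Its variables at position $(j,l)$ are $(o,u)$ and $(o,u')$, where
$$
o=(\mathbf{f}+j\one_k,\ \mathbf{g}+l\one_i).
$$
All constraints have the same weight. The construction takes time $2^{O(r)}\poly(n)=2^{n^{1/2+o(1)}}$.

For completeness, let $h$ be a labelling that satisfies all edges. Put $x_{ik}=(h(u),h(u'))\in\zz_q$ if $(i,k)$ is the index of an edge $(u,u')$, and $x_{ik}=0$ if it is unused. Define
$$
y_i(\mathbf{f})=\Big(\sum_k f_k\,x_{ik}\Big)\bmod m_1,
\qquad
t(\mathbf{f},\mathbf{g})=\Big(\sum_i g_i\,y_i(\mathbf{f})\Big)\bmod m_2 ,
$$
and assign $(t(o),h(u))$ to the variable $(o,u)$. In the constraint described above, the two variables at each position have the same tag, and their labels form the pair $x_{ik}\in\rho_{uu'}$. Moreover,
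\begin{align*}
y_i(\mathbf{f}+j\one_k)&=\big(y_i(\mathbf{f})+j\,x_{ik}\big)\bmod m_1,\\
t(\mathbf{f}+j\one_k,\mathbf{g}+l\one_i)&=\big(t(\mathbf{f}+j\one_k,\mathbf{g})+l\,y_i(\mathbf{f}+j\one_k)\big)\bmod m_2 .
\end{align*}
So the tags form a sharing of $x_{ik}$, and $\val(\Phi)=1$.

For soundness, an assignment gives each $o\in O$ a labelling $h_o$ of $U$. For a fixed edge and position, $o$ is uniform in $O$ when $(\mathbf{f},\mathbf{g})$ is. Hence $\Ex_e\sat_{\rho_e}$ equals the average, over $o\in O$, of the fraction of edges satisfied by $h_o$. This is at most $\delta$ if the formula is unsatisfiable.
\end{proof}

\section{Conclusion}

Theorem~\ref{thm:main} shows that, under ETH, tractability and NP-hardness have different boundaries for valued PCSPs. They differ as soon as one equivalence relation is allowed as a hard constraint.

This has a consequence for the algebraic approach. By the reduction theorem of~\cite{BBKVZ}, and still under ETH, the plurimorphisms of our templates have no valued minion homomorphism to those of any NP-hard template, such as Gap Label Cover. The same holds for any weaker notion of homomorphism that yields polynomial-time reductions. A classification of valued PCSPs thus needs more than two classes.

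Several questions remain open. Our reduction excludes running time $2^{(\log|\Phi|)^{2-\beta}}$ for every $\beta>0$ under ETH, whereas the compactness argument gives no explicit bound on the level that the algorithm needs. We do not know whether the problems are solvable in quasi-polynomial time, or whether ETH can be replaced by $\mathrm{P}\neq\mathrm{NP}$. It would also be interesting to determine which hard constraints preserve a sharp threshold.

Finally, our result does not settle the dichotomy question for crisp promise CSPs. Corollary~\ref{cor:variants}(ii) concerns the gap version of such a problem, and our rounding may violate a small constant fraction of the constraints. Whether intermediate problems exist when every constraint must be satisfied is, in our view, the most important question left.

\end{document}
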